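\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\mld{\operatorname{mld}}
\def\codim{\operatorname{codim}}

\begin{document}

\title{A symplectic L\^e--Ramanujam theorem for suspensions and for families of ICIS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\mu$-constant family of isolated hypersurface singularities in at least three variables becomes symplectically constant after one suspension: the embedded contact link, the Stein Milnor fibre and the symplectic monodromy of $f_t+y^k$ do not depend on $t$. In at least four variables, no suspension is needed for double points or for families of the form $f+th$. These results follow from a theorem on families of isolated complete intersection singularities (ICIS) which have a hypersurface section with constant total Milnor number. We deduce that the minimal log discrepancy is constant in $\mu$-constant families of hypersurfaces, and we obtain a short new proof of their equimultiplicity.
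\end{abstract}

\maketitle

\section{Introduction}

The theorem of L\^e and Ramanujam \cite{LR} says that a family of isolated hypersurface singularities of dimension $d\neq 2$ with constant Milnor number has constant topological type. See \cite{Parameswaran} for isolated complete intersection singularities (ICIS) and the recent preprint \cite{OAI1} for surfaces in $\C^3$. The link of a singularity also carries a contact structure \cite{Varchenko}, its Milnor fibre is a Stein domain, and its monodromy is a symplectomorphism. These data are much finer than the topology. For example, McLean \cite{McLean2} proved that the embedded contact link determines the multiplicity, whereas according to \cite{OAI2} the embedded topological type does not.

It is natural to ask whether these data are constant in a $\mu$-constant family $f_t$. The difficulty is that the Milnor radius of $f_t$ may tend to zero with $t$. The links of $f_t$ and $f_0$ are then separated by a cobordism which is smoothly trivial when $d\ge3$, but which is not known to be symplectically trivial. Fern\'andez de Bobadilla and Pe{\l}ka describe this problem in \cite[Section 1.1]{FP}. They note that even the comparison of the Milnor fibres as Liouville domains seems hard, and they develop the symplectic monodromy at radius zero in order to prove equimultiplicity without it. In this work we solve the problem for all families after one suspension, and without suspension for several large classes.

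Our setting is that of Carvalho, Nu\~no-Ballesteros, Or\'efice-Okamoto and Tomazella \cite{CNOT}. Let $\phi_t\colon\C^n\to\C^p$ and $g_t\colon \C^n\to\C$ be defined near the origin and holomorphic in $(t,x)$, with $t$ in a small disc $D$. Put
\[
X_t=\phi_t^{-1}(0),\qquad Y_t=X_t\cap g_t^{-1}(0).
\]
Suppose that $(X,0)=(X_0,0)$ is a singular ICIS of dimension $d=n-p$ and that $(Y,0)=(Y_0,0)$ is an ICIS of dimension $d-1$. We call $(Y_t)$ a \emph{hypersurface section} of the family $(X_t)$. The function $g_t$ need not be linear or generic. The \emph{total Milnor number} of $X_t$, or of $Y_t$, is the sum of the Milnor numbers of its singular points in a fixed small ball. By \cite[Theorem 1.1]{CNOT}, if the total Milnor number of $X_t$ is constant, then $X_t$ has only one singular point $z(t)$. Our main result is the following.

\begin{teo}\label{main}
Let $(X_t)_{t\in D}$ be a family of ICIS of dimension $d\geq 3$ with a hypersurface section $(Y_t)_{t\in D}$. Suppose that both have constant total Milnor number. Then, for $t$ small enough:
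\begin{enumerate}
\item the links of $(X_t,z(t))$ and $(X,0)$ are contactomorphic;
\item their Milnor fibres are Stein deformation equivalent;
\item if $p=1$, their embedded links are contactomorphic and their Milnor fibrations are Stein deformation equivalent.
\end{enumerate}
\end{teo}

When (3) holds for two function germs, we say that they have the same \emph{symplectic type}. In particular, their completed Milnor fibres are symplectomorphic and their symplectic monodromies are conjugate. For hypersurfaces we obtain:

\begin{teo}\label{hyp}
Let $f_t\colon(\C^n,0)\to(\C,0)$, $n\geq 3$, be a holomorphic family of germs with an isolated critical point and constant Milnor number. Then, for $t$ small enough:
\begin{enumerate}
\item for each $k\ge2$, the symplectic type of $f_t(x)+y^k$ is constant;
\item if $n\geq 4$, and either $f_0$ has multiplicity two or $f_t=f_0+th$, the symplectic type of $f_t$ itself is constant;
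\item the minimal log discrepancy of $(f_t^{-1}(0),0)$ is constant.
\end{enumerate}
\end{teo}

We follow the plan of L\^e and Ramanujam, with Smale's $h$-cobordism theorem replaced by its Stein version, due to Cieliebak and Eliashberg \cite{CE}. That version applies to subcritical cobordisms. Auyeung \cite[Section 10]{Auyeung}, in another Floer-theoretic approach to equimultiplicity, already remarked that the handles of the L\^e--Ramanujam cobordism could be cancelled if they were all subcritical. The new point is that a $\mu$-constant section allows us to arrange this. By the non-coalescence theorem of \cite{CNOT}, $g_t$ has no critical points on $X_t\smallsetminus\{z(t)\}$. Adding a large multiple of $|g_t|^2$ to the squared distance then removes all critical points of index $d$, for the same reason that the product of a Stein manifold with $\C$ is subcritical. We do this while keeping the outer boundary under control uniformly in $t$.

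The last section contains the proof of Theorem \ref{hyp} and a version of (1) for functions on an ICIS. It also recovers the equimultiplicity theorem of \cite{FP} directly from McLean's theorem. We do not settle the question for an arbitrary unsuspended family; see Remark \ref{open}.

\section{The contact link and the Stein Milnor fibre of an ICIS}

We write $B_r$ for the closed ball of radius $r$ centred at $0\in\C^n$, and spsh for strictly plurisubharmonic. A \emph{Stein domain} is a compact complex manifold with an spsh function which has the boundary as a regular level set. The complex tangencies to a regular level set of an spsh function form a contact structure. Two Stein domains are \emph{Stein deformation equivalent} if they are joined by a smooth family of Stein domains. In that case their boundaries are contactomorphic, by Gray's theorem, and their completions are exact symplectomorphic \cite[Chapter 11]{CE}.

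Let $(X,0)$ be an ICIS of dimension $d$ defined by $\phi\colon(\C^n,0)\to(\C^p,0)$, and let $r$ be small. The \emph{link} is the contact manifold $X\cap\partial B_r$. The \emph{Milnor fibre} is the Stein domain $\phi^{-1}(s)\cap B_r$, where $s$ is a regular value with $|s|\ll r$. By Hamm's theorem \cite{Hamm,Looijenga}, the link is $(d-2)$-connected and the Milnor fibre is $(d-1)$-connected.

Suppose that $p=1$. The \emph{embedded link} is the contact pair $(\partial B_r,X\cap\partial B_r)$. The members of a smooth family of closed contact pairs over an interval are contactomorphic as pairs, by Gray's theorem and the isotopy extension theorem for contact submanifolds \cite[Sections 2.2 and 2.6]{Geiges}. The \emph{Milnor fibration} is the family of Milnor fibres over a small circle $|s|=\sigma$, together with the extension of the family of boundaries to the disc $|s|\leq\sigma$. Two such objects are Stein deformation equivalent if they are joined by a smooth family of them. The symplectic monodromies, which are isotopy classes of compactly supported symplectomorphisms of the completed fibres, are then conjugate.

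We shall replace balls by other neighbourhoods. This is justified by a standard argument of Milnor \cite[Section 3]{Milnor}.

\begin{lem}\label{milnor}
Let $(V,0)\subset(\C^n,0)$ be an ICIS or $(\C^n,0)$ itself, and let $u_1,\dots,u_k$ be holomorphic germs vanishing at $0$. For $r$ small enough, the form
\[
a_0\,d|x|^2+\sum_{i=1}^k a_i\,d|u_i|^2
\]
is non-zero on $T_xV$ for all $x\in V\cap B_r\smallsetminus\{0\}$, all $a_0>0$ and all $a_1,\dots,a_k\geq0$.
\end{lem}

\begin{proof}
Normalise so that $\sum_{i\geq0} a_i=1$. The pairs $(x,a)$ for which the assertion fails form a semianalytic set. If no $r$ works, the curve selection lemma gives an analytic arc $(x(\tau),a(\tau))$, with $x(0)=0$, which lies in this set for $\tau>0$. For small $\tau>0$, the derivative of $|x(\tau)|^2$ is positive and those of the $|u_i(x(\tau))|^2$ are non-negative. So the form is positive on $x'(\tau)$, a contradiction.
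\end{proof}

\begin{defi}
A function is \emph{adapted} if it has the form
\[
\varrho=\chi(|x|^2)+\sum_{i=1}^k a_i|u_i|^2,
\]
with $u_i$ as above, $a_i\geq0$, and $\chi$ smooth with $\chi(0)=0$, $\chi'>0$, $\chi''\geq0$.
\end{defi}

\begin{remark}\label{adapted}
Adapted functions are spsh. Suppose that Lemma \ref{milnor} holds on $B_r$ for $V=X$ and that $0<c<\min_{\partial B_r}\varrho$. Then $B_r\cap\{\varrho\leq c\}$ can replace the ball in the definitions of the link, the Milnor fibre and the Milnor fibration. Indeed, first decrease $c$ below $r^2$, and then interpolate linearly between $\varrho$ and $|x|^2$. By the lemma, all the level sets in this compact family are regular on $X$, and hence on the fibres of $\phi$ close to $X$. If the lemma also holds on $B_r$ for $V=\C^n$, the same applies to the embedded link.

The sum of the squared norms of two coordinate systems is adapted for both. Hence all these notions are independent of the coordinates.
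\end{remark}

The next lemma is the source of subcriticality.

\begin{lem}\label{index}
Let $\rho$ be an spsh function and $g$ a holomorphic function on a complex manifold of dimension $d$. Let $A$ be a compact set on which $dg\neq0$. If $\Lambda$ is large enough, then $\rho+\Lambda|g|^2$, and every function sufficiently $C^2$-close to it, has index at most $d-1$ at each of its critical points in $A$.
\end{lem}

\begin{proof}
Cover $A$ by finitely many compact sets, each contained in a holomorphic chart whose last coordinate is $g$. Let $Q$ be the real Hessian of $\rho$ in such a chart, at a point of the corresponding compact set. There are constants $c,C>0$, independent of the point, such that $\|Q\|\le C$ and $Q(v)+Q(iv)\geq 2c|v|^2$.

Restrict $Q$ to $\C^{d-1}\times\{0\}$, and let $E$ be the sum of the eigenspaces with eigenvalue less than $c$. Then $E\cap iE=0$, so $\dim_{\mathbb R}E\leq d-1$. Hence $Q(v)\geq c|v|^2$ on a real subspace $P\subset\C^{d-1}$ of dimension $d-1$. On $(v,w)\in P\times\C$, the Hessian of $\rho+\Lambda|g|^2$ is at least
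\[
c|v|^2-2C|v||w|+(2\Lambda-C)|w|^2\ \geq\ \tfrac c2|v|^2+|w|^2,
\]
provided that $\Lambda$ is large. Thus it is positive definite on a subspace of real dimension $d+1$. The bound is uniform, so this persists under $C^2$-small perturbations.
\end{proof}

A \emph{Stein cobordism} is a compact complex manifold $W$ with boundary $\partial_-W\sqcup\partial_+W$, together with an spsh Morse function which has $\partial_-W$ and $\partial_+W$ as its regular minimum and maximum level sets. It is \emph{subcritical} if all critical points have index less than $\dim_\C W$. We use the following theorem of Cieliebak and Eliashberg (see \cite[Chapters 14 and 15]{CE} and \cite[Section 4]{CE2}).

\begin{teo}\label{hcob}
Let $W$ be a subcritical Stein cobordism of complex dimension at least $3$. Suppose that $W$ and $\partial_\pm W$ are simply connected and that $H_*(W,\partial_-W;\Z)=0$. Then $W$ has an spsh function without critical points which is constant on $\partial_-W$ and on $\partial_+W$.
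\end{teo}

The sign of the Levi form forces this function to be minimal on $\partial_-W$ and maximal on $\partial_+W$. Our last lemma will be used to pass from links to embedded links.

\begin{lem}\label{thick}
Let $N$ be a compact neighbourhood of $0\in\C^n$. For $\lambda\in[0,1]$, let $f_\lambda$ be a holomorphic function and $R_\lambda$ a smooth real function near $N$, both depending smoothly on $\lambda$, with $f_\lambda(0)=0$ and $R_\lambda(0)<0$. Suppose that:
\begin{enumerate}
\item[(a)] $df_\lambda\neq0$ on $N\smallsetminus\{0\}$, and $|f_\lambda|/|df_\lambda|\to0$ as $x\to0$, uniformly in $\lambda$;
\item[(b)] $0$ is a regular value of $R_\lambda$ on $f_\lambda^{-1}(0)\cap N$.
\end{enumerate}
Then, for all large $M$ and all $\lambda$, $0$ is a regular value of $R_\lambda+M|f_\lambda|^2$ on $N$.
\end{lem}

\begin{proof}
Otherwise there are $M_j\to\infty$, $\lambda_j\to\lambda$ and $x_j\to x$ such that, at $x_j$,
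\[
R_{\lambda_j}+M_j|f_{\lambda_j}|^2=0,\qquad \partial R_{\lambda_j}+M_j\overline{f_{\lambda_j}}\,df_{\lambda_j}=0.
\]
The first equation gives $x_j\neq0$ and $f_\lambda(x)=0$. By (a), $|f_{\lambda_j}|/|df_{\lambda_j}|\to0$ at $x_j$, whether or not $x=0$. By the second equation, $M_j|f_{\lambda_j}||df_{\lambda_j}|$ is bounded. Hence $M_j|f_{\lambda_j}|^2\to0$, so $R_\lambda(x)=0$ and $x\neq0$. In the limit, the second equation shows that $\partial R_\lambda$ is a multiple of $df_\lambda$ at $x$. This contradicts (b).
\end{proof}

\section{Main theorem}

We return to the families $(X_t)$ and $(Y_t)$ of the introduction. A \emph{critical point} of $g_t$ on $X_t$ is a point of $X_t$ where $(\phi_t,g_t)$ is not a submersion. This includes the singular points of $X_t$.

We fix a small ball $B=B_\epsilon$ in which $0$ is the only critical point of $g_0$ on $X$. We take it so small that Lemma \ref{milnor} holds on $B$ for $V=Y$, for $V=X$ with the function $g_0$ and, if $p=1$, for $V=\C^n$ with the functions $g_0,\phi_0$. If $p=1$, we also require that $0$ is the only critical point of $\phi_0$ in $B$.

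The following is the argument of \cite[Corollary 4.1]{CNOT}, with the ambient ICIS allowed to vary.

\begin{lem}\label{unique}
Both $(X_t)$ and $(Y_t)$ have constant total Milnor number if and only if, for small $t$, the function $g_t$ has exactly one critical point on $X_t\cap B$ and this point lies in $Y_t$.
\end{lem}

\begin{proof}
The L\^e--Greuel formula and conservation of number \cite{Greuel1,Looijenga} give
\begin{equation}\label{count}
\mu(X,0)+\mu(Y,0)=\sum_x\Big(\mu(X_t,x)+\mu\big(X_t\cap g_t^{-1}(g_t(x)),x\big)\Big),
\end{equation}
where $x$ runs over the critical points of $g_t$ on $X_t\cap B$. The second summand is positive at each of them.

Suppose that both total Milnor numbers are constant. Then the first summands add up to $\mu(X,0)$, and the second summands with $x\in Y_t$ add up to $\mu(Y,0)$. So all critical points lie in $Y_t$. They are the singular points of $Y_t$, and there is only one by \cite[Theorem 1.1]{CNOT}. The converse follows from \eqref{count} and the upper semicontinuity of the Milnor number.
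\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{unique}, $z(t)$ is the only critical point of $g_t$ on $X_t$. The critical locus is an analytic curve which maps finitely and bijectively to $D$, so $z(t)$ is holomorphic. After a translation, and after shrinking $D$, we may assume that $z(t)=0$. If $p=1$, conservation of the Milnor number shows that $0$ is also the only critical point of $\phi_t$ in $B$.

\smallskip
\emph{Step 1: a uniform family of domains.}
The function $|x|^2$ has no critical points on $Y$ in the shell $\epsilon/2\leq|x|\leq\epsilon$. By compactness, there are $\eta,\delta>0$ such that
\begin{equation}\label{shell}
\begin{gathered}
\text{$|x|^2$ has no critical points on $X_t\cap g_t^{-1}(w)\cap\{\epsilon/2\leq|x|\leq\epsilon\}$}\\
\text{for $|t|<\delta$ and $|w|\leq\eta$.}
\end{gathered}
\end{equation}
Fix a smooth convex function $\chi$ which vanishes on $[0,\epsilon^2/4]$, has positive derivative after $\epsilon^2/4$, and satisfies $\chi(\epsilon^2)>1$. For $\kappa\in[0,1]$, define
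\[
\Psi_{t,\kappa}=\chi(|x|^2)+\kappa|x|^2+\frac{|g_t|^2}{\eta^2},\qquad
\Omega_{t,s,\kappa}=\phi_t^{-1}(s)\cap B\cap\{\Psi_{t,\kappa}\leq1\}.
\]
These sets lie in the interior of $B$, and $\Psi_{t,\kappa}$ is adapted when $\kappa>0$.

We claim that $1$ is a regular value of $\Psi_{0,\kappa}$ on $X\cap B$ for every $\kappa\in[0,1]$, including $\kappa=0$. At points where $\chi'+\kappa>0$, this is Lemma \ref{milnor}. At the other points of the level set we have $|g_0|=\eta$ and $d\Psi_{0,0}=\eta^{-2}d|g_0|^2$. This is non-zero because $g_0$ has no critical points on $X\cap B\smallsetminus\{0\}$.

By compactness, we can shrink $\delta$ so that, for $|t|,|s|<\delta$ and \emph{all} $\kappa\in[0,1]$, the fibre $\phi_t^{-1}(s)$ is smooth along $\{\Psi_{t,\kappa}=1\}$ and has it as a regular level set. Therefore the $\partial\Omega_{t,s,\kappa}$ with $\kappa>0$ form a smooth family of contact manifolds over a connected base.

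The pairs $(t,s)$ for which $s$ is a regular value of $\phi_t|_B$ form the complement of the discriminant of $(t,x)\mapsto(t,\phi_t(x))$. For small $\delta$ the discriminant is a proper analytic subset \cite{Looijenga}, so its complement is connected. Over this complement, the $\Omega_{t,s,\kappa}$ with $\kappa>0$ form a smooth family of Stein domains. Applying Remark \ref{adapted} at $t=0$, we obtain, for $|t|<\delta$ and $0<\kappa\leq1$:
\begin{equation}\label{outer}
\begin{gathered}
\text{$\partial\Omega_{t,0,\kappa}$ is contactomorphic to the link of $(X,0)$, and}\\
\text{$\Omega_{t,s,\kappa}$ is Stein deformation equivalent to its Milnor fibre,}
\end{gathered}
\end{equation}
for any regular value $s$ with $|s|<\delta$. If $p=1$, every $s\neq0$ is regular, and the same argument applies to the Milnor fibration.

\smallskip
\emph{Step 2: a subcritical cobordism.}
From now on $t$ is fixed. Choose $r<\epsilon/2$ such that Lemma \ref{milnor} holds on $B_r$ for $V=X_t$ with $g_t$ and, if $p=1$, for $V=\C^n$ with $g_t,\phi_t$. The compact set
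\[
A=X_t\cap\{r\leq|x|\leq\epsilon/2\}
\]
contains no critical point of $g_t$. Choose $\kappa\in(0,1]$ so small that Lemma \ref{index} holds for $A$, $\rho=|x|^2$, $g=g_t$ and $\Lambda=1/(\kappa\eta^2)$. This $\kappa$ depends on $t$, which is why Step 1 had to be uniform in $\kappa$. Write $\Psi=\Psi_{t,\kappa}$ and $\Omega=\Omega_{t,0,\kappa}$.

By Lemma \ref{milnor}, $\Psi$ has no critical points on $\Omega$ with $0<|x|\leq r$. It has none with $|x|\geq\epsilon/2$ either. Indeed, $|g_t|\le\eta$ on $\Omega$, and the restriction of $d\Psi$ to a fibre of $g_t$ is $(\chi'+\kappa)\,d|x|^2$, which is non-zero there by \eqref{shell}. So the critical points on $\Omega\smallsetminus\{0\}$ form a compact subset of the interior of $A$, where
\[
\Psi=\kappa\,(|x|^2+\Lambda|g_t|^2).
\]
Choose $0<c_1<c_2<1$ with $c_1<\kappa r^2$ and with no critical values in $[c_2,1]$. Put
\[
W=\Omega\cap\{c_1\leq\Psi\leq c_2\}.
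\]
All the critical points lie in the interior of $W$. A $C^2$-small perturbation of $\Psi$, supported near them, is an spsh Morse function. By Lemma \ref{index}, it makes $W$ a subcritical Stein cobordism.

\smallskip
\emph{Step 3: the topology of $W$.}
By Remark \ref{adapted}, $\partial_-W$ is the link of $(X_t,0)$. By \eqref{outer}, $\partial_+W\cong\partial\Omega$ is the link of $(X,0)$. Both are simply connected, since $d\geq3$. The manifold $W$ is obtained from a collar of $\partial_+W$ by attaching handles of index at least $d+1$, so it is simply connected too.

For a small regular value $s$, put $F=\Omega_{t,s,\kappa}$ and $F'=F\cap\{\Psi\leq c_1\}$. These are Milnor fibres of $(X,0)$ and $(X_t,0)$, so they are $(d-1)$-connected. By Ehresmann's lemma, the closure of $F\smallsetminus F'$ is diffeomorphic to $\Omega\cap\{\Psi\geq c_1\}$, and hence to $W$. Excision gives
\[
H_j(W,\partial_-W;\Z)=H_j(F,F';\Z)=0\qquad\text{for } j\leq d-1.
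\]
For $j\geq d$ this group vanishes because $W$ is subcritical. Theorem \ref{hcob} now provides an spsh function $\theta$ on $W$ without critical points, constant on each boundary component.

\smallskip
\emph{Step 4: links and Milnor fibres.}
We first glue $\theta$ to $\Psi$. Normalise so that $\theta=0$ on $\partial_-W$, and extend $\theta$ smoothly past $\partial W$. On a thin collar $\{|\Psi-c_1|\leq\nu\}$ in $\Omega$, choose a vector field $\xi$ with $\xi\Psi=1$. For $\nu$ small, $\theta$ is spsh and $\xi\theta>0$ on the collar. Take $K$ with $K\xi\theta\geq2$ there. Then $K\theta+c_1-\Psi$ is negative at the inner end of the collar and positive at the outer end. A regularised maximum of $\Psi$ and $K\theta+c_1$ is spsh and has positive derivative along $\xi$. It agrees with the first function near the inner end and with the second near the outer end.

We repeat this construction at $\partial_+W$, passing from $K\theta+c_1$ to a steep affine function of $\Psi$. The result is an spsh function $\vartheta$ on $\Omega$, \emph{with no critical points on $\Omega\smallsetminus\{0\}$}, such that
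\[
\vartheta=\Psi\ \text{ near }\Omega\cap\{\Psi\leq c_0\},\qquad \vartheta=a\Psi+b\ \text{ near }\partial\Omega,
\]
for some $0<c_0<c_1$, $a>0$ and $b\in\mathbb R$. The level sets $\{\vartheta=c\}$, for $c_0\leq c\leq a+b$, join the link of $(X_t,0)$ to $\partial\Omega$. Gray's theorem and \eqref{outer} give (1).

Extend $\vartheta$ to a smooth function $\Theta$ on a neighbourhood of $\Omega$ in $\C^n$, still equal to $\Psi$ near $\Omega\cap\{\Psi\leq c_0\}$ and to $a\Psi+b$ near $\partial\Omega$. The compact sets
\[
N_\sigma=\{x\in B:\ \Psi(x)\leq1+\sigma,\ |\phi_t(x)|\leq\sigma\}
\]
shrink to $\Omega$ as $\sigma\to0$. On $\Omega\cap\{c_0<\Psi<1\}$ we have $c_0<\vartheta<a+b$, because $\vartheta$ has no critical points. Hence, for small $\sigma$, the following hold on $N_\sigma$:
\begin{equation}\label{ends}
\begin{gathered}
\text{$\Theta=\Psi$ wherever $\min(\Theta,\Psi)\leq c_0$;}\\
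\text{$\Theta-a-b$ and $\Psi-1$ have the same sign.}
\end{gathered}
\end{equation}
For a small regular value $s$, the restriction of $\Theta$ to $\Omega_{t,s,\kappa}$ is spsh and has no critical values in $[c_0,a+b]$. By \eqref{ends}, its sublevel sets form a family of Stein domains from $\Omega_{t,s,\kappa}\cap\{\Psi\leq c_0\}$ to $\Omega_{t,s,\kappa}$. With Remark \ref{adapted} and \eqref{outer}, this gives (2). If $p=1$, we let $s$ run over a small circle and obtain the assertion about Milnor fibrations in (3).

\smallskip
\emph{Step 5: embedded links.}
Let $p=1$. Since the Milnor number is constant, the L\^e--Saito--Teissier criterion (see \cite{LS,Greuel2}) gives $|\partial\phi_\tau/\partial\tau|\leq C|d\phi_\tau|$ near $(\tau,x)=(0,0)$, where $d$ is taken with respect to $x$. Combining it with the {\L}ojasiewicz gradient inequality for $(\tau,x)\mapsto\phi_\tau(x)$, we get
\[
|\phi_\tau|^\beta\leq C'|d\phi_\tau|\qquad\text{for some }0<\beta<1.
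\]
So, if $\delta$ was chosen small enough, $|\phi_\tau|/|d\phi_\tau|\to0$ as $x\to0$, uniformly for $|\tau|<\delta$. This is hypothesis (a) of Lemma \ref{thick}.

The function $\Theta$ is spsh near $0$. At the other points of $\Omega$, its Levi form is positive on $\ker d\phi_t$, while the Levi form of $|\phi_t|^2$ is $|d\phi_t|^2$. Hence $\Theta+M_0|\phi_t|^2$ is spsh near $\Omega$ for some $M_0$. Fix $\sigma$ so small that it is spsh on $N_\sigma$, that \eqref{ends} holds, and that $N_\sigma$ lies in the interior of $B$. We apply Lemma \ref{thick} to the following three families $(f,R,N)$:
\begin{align*}
&\big(\phi_{\lambda t},\ \Psi_{\lambda t,\kappa}-1,\ B\big), && 0\leq\lambda\leq1,\\
&\big(\phi_t,\ (1-\lambda)(\Psi-1)+\lambda(\Theta-a-b),\ N_\sigma\big), && 0\leq\lambda\leq1,\\
&\big(\phi_t,\ \Theta-c,\ N_\sigma\big), && a+b\geq c\geq c_0.
\end{align*}
In each case $R(0)<0$. Hypothesis (b) holds for the first family by Step 1 and for the third by Step 4. In the second family, the zero set of $R$ on $X_t$ is $\partial\Omega$, by \eqref{ends}, and near it $R$ is a positive multiple of $\Psi-1$. So (b) holds there too.

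Take $M$ large enough for all three families, with $M\geq M_0$ and $M\sigma^2>\max(1,\sup|R|)$. Then each $R+M|f|^2$ is spsh on $N$, is positive on $\partial N$, and has $0$ as a regular value. Its zero set $S$ is a closed contact manifold, and it is transverse to $f^{-1}(0)$ by (b). We obtain three consecutive families of contact pairs $(S,S\cap f^{-1}(0))$. The first pair is cut out by
\[
\Psi_{0,\kappa}+M|\phi_0|^2=1
\]
in $B$. By \eqref{ends}, the last pair is cut out by $\Psi+M|\phi_t|^2=c_0$, and it lies in $B_r$. Both functions are adapted. By Remark \ref{adapted}, these pairs are the embedded links of $(X,0)$ and $(X_t,0)$. This completes the proof of (3).
\end{proof}

\begin{remark}\label{open}
If the Milnor numbers of all generic linear sections are constant, the family is Whitney equisingular and has a uniform Milnor radius, so the conclusions follow from Gray's theorem alone. Theorem \ref{main} asks for a single section, which we are free to choose, and does not assume a uniform radius. The section is needed to exclude critical points of index $d$ in Step 2. We do not know whether every $\mu$-constant family has a $\mu$-constant hypersurface section. For families without one, the problem remains open.
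\end{remark}

\section{Applications}

\subsection{}
A suspension always has a $\mu$-constant section. This gives Theorem \ref{hyp}(1), in the following stronger form.

\begin{cor}\label{susp}
Let $f_t\colon(\C^n,0)\to(\C,0)$ be a holomorphic family of germs with an isolated critical point. Let $h\colon(\C^m,0)\to(\C,0)$ have an isolated critical point, with $m\geq1$ and $n+m\geq4$. Then $\mu(f_t)$ is constant if and only if the symplectic type of $f_t(x)+h(y)$ is constant.
\end{cor}

\begin{proof}
Suppose that $\mu(f_t)$ is constant. Let $g$ be a generic linear form in $y$. If $m\geq2$, the restriction $h'$ of $h$ to $\{g=0\}$ has an isolated critical point; if $m=1$, we put $\mu(h')=1$. The hypersurface $X_t=\{f_t+h=0\}$ and its section $Y_t=X_t\cap\{g=0\}$ are singular only at the origin, with Milnor numbers $\mu(f_t)\mu(h)$ and $\mu(f_t)\mu(h')$. So Theorem \ref{main} applies near each value of $t$.

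Conversely, the Milnor fibre determines $\mu(f_t)\mu(h)$.
\end{proof}

The same argument works for families of functions on a fixed ICIS, as considered in \cite[Section 4]{CNOT}.

\begin{cor}
Let $(X,0)$ be an ICIS of dimension at least $3$, let $f_t\colon(X,0)\to(\C,0)$ be a family with an isolated critical point and constant Milnor number, and let $k\geq2$. Then the cyclic covers
\[
Z_t=\{(x,y)\in X\times\C:\ f_t(x)=y^k\}
\]
have contactomorphic links and Stein deformation equivalent Milnor fibres.
\end{cor}

\begin{proof}
By conservation of number, $0$ is the only critical point of $f_t$ in a fixed ball. A point $(x,y)$ is critical for the function $y$ on $Z_t$ if and only if $x$ is critical for $f_t$. So the origin is the only such point, and Lemma \ref{unique} and Theorem \ref{main} apply.
\end{proof}

\subsection{}
We now prove Theorem \ref{hyp}(2), where no variable is added.

\begin{cor}
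Let $f_t\colon(\C^n,0)\to(\C,0)$, $n\geq4$, be a $\mu$-constant family such that $f_0$ has multiplicity two. Then the symplectic type of $f_t$ is constant for small $t$.
\end{cor}

\begin{proof}
By the splitting lemma with parameters, there are coordinates centred at the origin, depending holomorphically on $t$, in which
\[
f_t=\tilde f_t(x_1,\dots,x_{n-1})+x_n^2.
\]
The family $\tilde f_t$ is $\mu$-constant, so Corollary \ref{susp} applies.
\end{proof}

This covers all isolated compound Du Val singularities, that is, all Gorenstein terminal singularities of dimension three.

Parusi\'nski \cite{Parusinski} proved that $\mu$-constant families of the form $f+th$ are topologically trivial. For these families a suitable section is the base locus of the pencil, after a harmless modification.

\begin{cor}
Let $f_t=f+th\colon(\C^n,0)\to(\C,0)$, $n\geq4$, have constant Milnor number $\mu$ for small $t$. Then the symplectic type of $f_t$ is constant for small $t$.
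\end{cor}

\begin{proof}
Put $g=h+\sum_i\lambda_ix_i^{\mu+2}$. As a function of $(x,\lambda)$, it is a submersion on $(f^{-1}(0)\smallsetminus\{0\})\times\C^n$. By Sard's theorem, we can fix $\lambda$ so that $Y=\{f=g=0\}$ is an ICIS.

A germ with Milnor number $\mu$ is $(\mu+1)$-determined. So $f+tg$ is right equivalent to $f_t$ for each small $t$, and by Remark \ref{adapted} it has the same symplectic type. The family $X_t=\{f+tg=0\}$ is $\mu$-constant, and its section $X_t\cap\{g=0\}=Y$ does not depend on $t$. Theorem \ref{main} applies.
\end{proof}

\subsection{}
When $k$ is large, $f+y^k$ retains much of the algebraic information of $f$. So Corollary \ref{susp} has consequences for arbitrary $\mu$-constant families. We use two theorems of McLean; by finite determinacy, we may assume that our germs are polynomials.
\begin{enumerate}
\item[(M1)] Isolated hypersurface singularities with contactomorphic embedded links have the same multiplicity \cite{McLean2}.
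\item[(M2)] Let $(Z,0)$ be a normal isolated Gorenstein singularity whose link $L$ has $H^1(L;\mathbb Q)=0$. Then the contact manifold $L$ determines whether the minimal discrepancy $\mld(Z,0)-1$ is non-negative and, if so, its value \cite{McLean1}.
\end{enumerate}

The first consequence is the main theorem of Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP}. Only the proof is new.

\begin{cor}
A $\mu$-constant family of isolated hypersurface singularities is equimultiple.
\end{cor}

\begin{proof}
Take $k$ larger than the multiplicity of $f_0$, and put $h=y_1^k+y_2^k+y_3^k$. For small $t$, the germs $f_t$ and $f_t+h$ have the same multiplicity. Apply Corollary \ref{susp} and (M1).
\end{proof}

The second consequence is Theorem \ref{hyp}(3). The constancy of the spectrum already implies that being canonical, or log canonical, is preserved in a $\mu$-constant family. We have not found the following finer statement in the literature.

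\begin{teo}
Let $f_t\colon(\C^n,0)\to(\C,0)$, $n\geq3$, be a $\mu$-constant family. Then the minimal log discrepancy of $(f_t^{-1}(0),0)$ is constant. In particular, if one member is terminal, then all are.
\end{teo}

\begin{proof}
For a germ $f$ with an isolated critical point, write $\alpha(f)=\mld(f^{-1}(0),0)$. It is a non-negative integer or $-\infty$. Let $C_j(f)$ be the set of formal arcs $\gamma$ in $\C^n$ with $\gamma(0)=0$ and $\operatorname{ord}f(\gamma)\geq j$. By inversion of adjunction and the description of log discrepancies in terms of jets \cite{EMY},
\[
\alpha(f)=\inf_{j\geq0}\big(\codim C_j(f)-j\big).
\]
We claim that
\begin{equation}\label{jets}
\codim C_j(f+y^k)\geq\codim C_j(f)+1,\quad\text{with equality if } j\leq k.
\end{equation}
The right-hand side is the codimension for $f$ regarded as a function of $(x,y)$. If $j\leq k$, the term $y^k$ does not affect the condition defining $C_j$, so equality holds. In general, $f+y^k$ is equivalent to $f+\lambda y^k$ for all $\lambda\neq0$. In a finite jet space, the sets $C_j(f+\lambda y^k)$ are cones for the action that rescales the parameter of the arc. Their dimension is therefore upper semicontinuous in $\lambda$, and letting $\lambda\to0$ proves \eqref{jets}.

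If $\alpha(f)$ is finite, the infimum is attained, and \eqref{jets} gives $\alpha(f+y^k)=\alpha(f)+1$ for all large $k$. If $\alpha(f)=-\infty$, then \eqref{jets} shows that $\alpha(f+y^k)$ is negative, hence $-\infty$, for all large $k$. In both cases, $\alpha(f)$ is the minimal discrepancy of $\{f+y^k=0\}$ for large $k$.

Now fix $t$, and take $k$ large for both $f_0$ and $f_t$. The links of $f_0+y^k$ and $f_t+y^k$ are simply connected, and they are contactomorphic by Corollary \ref{susp}. By (M2), $\alpha(f_t)=\alpha(f_0)$.
\end{proof}

\end{document}
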